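\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathrm{F}}
\newcommand{\Nr}{\mathrm{Nr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\Cond}{\mathbf{C}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vo}{\mathfrak{o}}
\newcommand{\vp}{\mathfrak{p}}
\newcommand{\vq}{\mathfrak{q}}
\newcommand{\vl}{\mathfrak{l}}
\newcommand{\vm}{\mathfrak{m}}
\newcommand{\vn}{\mathfrak{n}}
\newcommand{\vd}{\mathfrak{d}}
\newcommand{\vb}{\mathfrak{b}}
\newcommand{\vr}{\mathfrak{r}}
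\newcommand{\vN}{\mathfrak{N}}
\newcommand{\vD}{\mathfrak{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\lle}{\preccurlyeq}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\rk}{rk}

\title[Beyond Weyl's Subconvex Bound]{Beyond Weyl's Subconvex Bound for Cube-Free Hecke Characters: Outside a Small Exceptional Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a square-free level and an archimedean type over a totally real field, with analytic conductor $C$. For any $\kappa>0$ we prove a hybrid subconvex bound with exponent below $1/6$ for all but $O(C^{\kappa})$ of the corresponding Hecke characters. Cube-free levels are allowed if the components at the square part are fixed. The proof combines an amplified Motohashi formula with a large sieve inequality for bounded coefficients, valid for arbitrary sets of characters slightly larger than the square root of the modulus.
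\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Sub-Weyl Bounds via Motohashi's Formula}

Let $\chi$ be a unitary Hecke character of a number field $\F$, of analytic conductor $\Cond(\chi)$. The Weyl bound
\begin{equation}\label{Weyl}
L(\tfrac12,\chi)\ll_{\F,\epsilon}\Cond(\chi)^{\frac16+\epsilon}
\end{equation}
is classical for the Riemann zeta function. Conrey--Iwaniec \cite{CI} derived it for quadratic Dirichlet characters from a cubic moment, and Petrow--Young \cite{PY1,PY2} reached all Dirichlet characters. Over number fields, Nelson \cite{Ne} treated cube-free levels with trivial archimedean component. Balkanova--Frolenkov--Wu \cite{BFW} proved \eqref{Weyl} for every character of cube-free level over a totally real field.

Smaller exponents are known when the conductor factors flexibly: in the $t$-aspect \cite{Bo}, for high prime powers \cite{Mi} and for smooth moduli \cite{Ir}. In those cases one also has twelfth moment bounds \cite{HB,MW,Nu,MZ}, which limit the number of large values. For a general square-free level, such as a product of two large primes, the best count we have found in the literature comes from the fourth moment. In a family of conductor $C$ it allows $C^{1/3+4\delta+\epsilon}$ values larger than $C^{1/6-\delta}$. Our central result replaces this exponent by an arbitrarily small one.

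Let $\chi_0$ have cube-free level $\vN=\vq\vr^2$, with $\vq$ and $\vr$ square-free and coprime, and let $B\geq2$. For a primitive character $\rho$ of $(\vo/\vq)^\times$, let $\mathcal F(\rho)$ be the set of unitary Hecke characters $\chi$ of level $\vN$ such that:
\begin{itemize}
\item[(1)] $\chi$ restricts to $\rho$ on $\prod_{\vp\mid\vq}\vo_\vp^\times$, and agrees with $\chi_0$ on $\prod_{\vp\mid\vr}\vo_\vp^\times$;
\item[(2)] $\Cond(\chi_v\chi_{0,v}^{-1})\leq B$ at every $v\mid\infty$.
\end{itemize}
Since the dual of $\vo^\times$ is compact, no $\mathcal F(\rho)$ is empty once $B$ is large in terms of $\F$.

\begin{theorem}\label{Main}
For every $\kappa>0$ there is $\delta>0$, depending only on $\kappa$, with the following property. Let $\F$ be a number field and $\chi_0$ a unitary Hecke character of cube-free level. If $\F$ has complex places, assume $\Cond(\chi_{0,v})\leq B$ at those places. Then for all but $O_{\F,B,\kappa}(\Cond(\chi_0)^\kappa)$ primitive characters $\rho$ modulo $\vq$ we have
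$$|L(\tfrac12,\chi)|\leq\Cond(\chi)^{\frac16-\delta}\qquad\text{for every }\chi\in\mathcal F(\rho).$$
\end{theorem}

For totally real $\F$ the hypotheses are those of \cite[Theorem 1.1]{BFW}. The case $\F=\mathbb Q$, $\vr=1$ reads as follows.

\begin{corollary}
Let $q$ be square-free, $t\in\mathbb R$ and $C=q(1+|t|)$. All but $O_\kappa(C^\kappa)$ primitive Dirichlet characters $\chi$ modulo $q$ satisfy
$$\max_{|u-t|\leq1}|L(\tfrac12+iu,\chi)|\ll C^{\frac16-\delta}.$$
\end{corollary}

\begin{remark}
One would like to have no exceptions at all, or at least the relation $\delta\approx\kappa/12$ that a twelfth moment bound would give. We prove neither, and our $\delta$ is very small. The exceptional set may depend on the components of $\chi_0$ at $\vr$ and at infinity.
\end{remark}

We start from Wu's version of Motohashi's formula \cite[Theorem 1.5]{Wu}, in the form of \cite[Theorem 1.2]{BFW}. Let $S$ be a finite set of places containing the archimedean ones and the divisors of the different $\vD$. Let $\Psi=\otimes_v\Psi_v$ be a Schwartz function on $\Mat_2(\mathbb A)$ with $\Psi_\vp=\id_{\Mat_2(\vo_\vp)}$ for $\vp\notin S$. With the local weights recalled in \S\ref{Weights}, put
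$$w(\pi)=\prod_{v\mid\infty}h_v(\pi_v)\prod_{\vp\in S}H_\vp(\pi_\vp),\qquad
\widetilde w(\omega)=\prod_{v\mid\infty}\widetilde h_v(\omega_v)\prod_{\vp\in S}\widetilde H_\vp(\omega_\vp).$$
Write $\pi(\chi)=\pi(\chi,\chi^{-1})$. The group of unitary Hecke characters carries the Haar measure equal to $d\tau/2\pi$ on each line $\{\chi|\cdot|^{i\tau}\}$.

\begin{theorem}[Wu]\label{Moto}
We have $h(\Psi)+DS(\Psi)=\widetilde h(\Psi)+DG(\Psi)$, where
\begin{align*}
h(\Psi)&=\sum_\pi\frac{L(\frac12,\pi)^3\,w(\pi)}{2\Lambda_\F(2)L(1,\pi,\mathrm{Ad})}
+\int\frac{|L(\frac12,\chi)|^6\,w(\pi(\chi))}{2\Lambda_\F(2)|L(1,\chi^2)|^2}\,d\chi,\\
\widetilde h(\Psi)&=\frac1{\zeta_\F^*}\int|L(\tfrac12,\omega)|^4\,\widetilde w(\omega)\,d\omega,\\
DG(\Psi)&=\frac1{\zeta_\F^*}\sum_\pm\pm\operatorname*{Res}_{s=\pm1/2}\zeta_\F(\tfrac12+s)^2\zeta_\F(\tfrac12-s)^2\,\widetilde w(|\cdot|^s).
\end{align*}
Here $\pi$ runs over the cuspidal representations of $\PGL_2(\mathbb A)$, $\Lambda_\F$ is the completed zeta function, and $\zeta_\F^*$ is the residue of $\zeta_\F$. The term $DS(\Psi)$ is the residue at $s=1/2$ of $w(\pi(|\cdot|^s))$ times a fixed meromorphic function.
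\end{theorem}

\subsection{Main Local Results}

Put $C_v=\Cond(\chi_{0,v})$ and $C=\prod_vC_v$, and fix a small $\epsilon>0$. Given $\rho$, we define a target set $X_v$ of unitary characters of $\F_v^\times$. At a finite place it consists of the characters whose restriction to the units is the one prescribed for $\mathcal F(\rho)$. At $v\mid\infty$ it consists of the $\mu|\cdot|^{i\tau}$ with $\Cond(\mu\chi_{0,v}^{-1})\leq B$ and $|\tau|\leq1$.

\begin{definition}
A test function $\Psi_v$ is \emph{adapted} if it has the following properties, in which $h_v,\widetilde h_v$ are to be read as $H_\vp,\widetilde H_\vp$ at a finite place.
\begin{itemize}
\item[(A1)] $h_v\geq0$ on generic unitary representations, and $h_v(\pi(\mu))\gg1$ for $\mu\in X_v$.
\item[(A2)] $\widetilde h_v(\omega)\ll C_v^{O(\epsilon)}$ for unitary $\omega$. At a finite place it vanishes for $\Cond(\omega)>C_v$. At an infinite place it is $O_A(\Cond(\omega)^{-A})$ for every $A$ when $\Cond(\omega)\geq C_v^{1+\epsilon}$.
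\item[(A3)] At $s=\pm1/2$ the function $\widetilde h_v(|\cdot|^s)$ is holomorphic if $v$ is finite, and has a pole of bounded order otherwise. Its $n$-th Laurent coefficient there is $O_n(C_v^{1+O(\epsilon)})$.
\end{itemize}
\end{definition}

Let $k$ be a field with $p$ elements, and let $\rho,\eta$ be non-trivial characters of $k^\times$. Define
\begin{equation}\label{DefG}
Q_\rho(t)=\sum_{y\in k^\times}\rho\Big(\frac{(y+1)(y+t)}{y(t-1)}\Big)\quad(t\neq0,1),\qquad
G(\rho,\eta)=\frac1p\sum_{t\neq0,1}Q_\rho(t)\eta(t).
\end{equation}
We set $G(\rho,1)=1$ by convention.

\begin{theorem}\label{Local}
(1) Adapted test functions exist at all $v\mid\vN\vD\infty$. They do not depend on $\rho$ if $v\nmid\vq$, and depend only on $\rho_\vp$ if $v=\vp\mid\vq$.

\noindent(2) Let $\vp\mid\vq$, and let a unitary $\omega$ restrict on $\vo_\vp^\times$ to a character $\eta$ modulo $\vp$. Then $\widetilde H_\vp(\omega)=c\cdot G(\rho_\vp,\eta)$, where $c\ll1$ depends only on $\omega$ and $\rho_\vp(-1)$.

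\noindent(3) We have $|G(\rho,\eta)|\leq2$. Let $\rho_1,\dots,\rho_{2n}$ be non-trivial, and suppose that some $\rho_i$ differs from $\rho_j^{\pm1}$ for all $j\neq i$. Then
$$\sum_\eta\prod_{i=1}^nG(\rho_i,\eta)\overline{G(\rho_{n+i},\eta)}\ll_np^{1/2}.$$
\end{theorem}

\subsection{Main Global Steps}

An amplifier of length $P$ reduces the relative size of the degenerate term by a power of $P$. It also multiplies the trivial bound for the fourth moment side by $P$. To recover this loss we sum the formula over a supposedly large set of exceptional $\rho$. By Theorem \ref{Local} (3), for a suitable divisor $\vq_1$ of $\vq$, the dual weights then cancel outside a set $\cW$ of slightly more than $\Nr(\vq_1)^{1/2}$ characters modulo $\vq_1$.

It remains to show that the fourth moment does not concentrate on $\cW$. We do this on average over the twists $\xi$ that the amplifier itself introduces. A \emph{box} will mean a set $\{x\in\F_\infty:|x_v-y_v|\leq Y_v\text{ for all }v\mid\infty\}$.

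\begin{theorem}\label{Sieve}
For every integer $M\geq1$ there is $0<c(M)\leq1$ with the following property. Let $\vq$ be a square-free ideal of norm $q$, let $\vb$ be an ideal prime to $\vq$, and let $1\leq\Lambda\leq q^{c(M)}$. Let $\Xi$ be a set of primitive characters whose moduli are prime to $\vq\vb$ and have norm at most $\Lambda$. Let $\cW$ be any set of at most $\Lambda^Mq^{1/2}$ characters modulo $\vq$. Suppose that $a:\vo\to\mathbb C$ satisfies $|a|\leq1$ and is supported on the intersection of a class modulo $\vb$ with a box of volume $N\cdot\Nr(\vb)$, where $N\geq q$. Then
$$\sum_{\xi\in\Xi}\sum_{\eta\in\cW}\Big|\sum_xa(x)\eta(x)\xi(x)\Big|^2\ll_{\F,M,\epsilon}q^\epsilon\Lambda^{1/M}N^2.$$
\end{theorem}

A single term on the left can be as large as $q^{-\epsilon}N^2$. For $N=q\Lambda$, the length we need, the classical large sieve gives $\Lambda N^2$.

\subsection{Discussion on Methods}

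Amplification is due to Duke--Friedlander--Iwaniec \cite{DFI}. The sum $G(\rho,\eta)$ is a variant of the double character sum of \cite{CI,PY1}, whose hypergeometric nature is discussed by Xi \cite{Xi}. We bound its correlations with Katz's theory of Mellin transforms \cite{Ka12}. Using high moments to handle a very small set of $\rho$ follows Karatsuba's treatment of double character sums. The choice of $\vq_1$ is the ``spread'' reduction familiar from the sunflower problem \cite{ALWZ}.

For $|\cW|\leq q^{1/2}\Lambda^{-8}$, Theorem \ref{Sieve} follows from duality and Poisson summation, as in the large value theorems of Hal\'asz--Montgomery and Huxley \cite[Chapter 9]{IK}. Our sets lie just beyond this range. Like Guth--Maynard \cite{GM} (see \cite{CGL} for characters), we distinguish sets by their additive energy and make use of the boundedness of the coefficients. Small energy is handled by the finite field Barnes identity of Helversen-Pasotto \cite{HP}. Large energy is handled by replacing sharp spectral projections with multipliers that are bounded on $L^\infty$.

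\section{Preliminaries}

\subsection{Notation and Convention}

Implied constants may depend on $\F,B,\kappa,\epsilon$ and on the integer parameters of a statement. We write $X\lle Y$ for $|X|\ll C^{O(\epsilon)}Y$, where the constant in the exponent is independent of $\epsilon$. In \S\ref{Bilinear} and \S\ref{SieveProof}, $q$ takes the place of $C$. A bounded factor for each prime dividing the level is absorbed by this notation, and so is a sum over its divisors. Characters modulo an ideal, including the trivial one, vanish on non-units.

A box of volume $V$ contains $O(1+V/\Nr(\mathfrak a))$ points of any coset of a fractional ideal $\mathfrak a$. If it is centred at $0$, it contains $O(V/\Nr(\mathfrak a))$ non-zero points of $\mathfrak a$. Both facts follow from $|\Nr(x)|\geq\Nr(\mathfrak a)$ for $0\neq x\in\mathfrak a$.

\subsection{Local Weights}\label{Weights}

Let $\pi$ be a generic unitary representation of $\PGL_2(\F_v)$, realized in its Kirillov model with the $L^2$-norm, and let $Z(\varphi)=\int_{\F_v^\times}\varphi(y)\,d^\times y$. Then
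\begin{align}
h_v(\pi)&=\sum_\varphi Z\big(\pi(\Psi_v|\det|)\varphi\big)\,\overline{Z(\varphi)},\label{Defh}\\
\widetilde h_v(\omega)&=\int_{(\F_v^\times)^4}\Psi_v\begin{pmatrix}x_1&x_2\\x_3&x_4\end{pmatrix}\omega\Big(\frac{x_1x_4}{x_2x_3}\Big)\prod_{i=1}^4|x_i|^{1/2}\,d^\times x_i,\label{Defht}
\end{align}
where $\varphi$ runs over an orthonormal basis; see \cite[\S2.3 and Lemma 3.2]{B­FW}. At finite places,
$$H_\vp(\pi)=h_\vp(\pi)\frac{L(1,\pi\times\pi)}{L(\frac12,\pi)^3},\qquad
\widetilde H_\vp(\omega)=\frac{\widetilde h_\vp(\omega)}{L(\frac12,\omega)^2L(\frac12,\omega^{-1})^2}.$$
Normalizing factors $\asymp1$ are irrelevant below, so in computations we give $\vo_\vp^\times$ and $\GL_2(\vo_\vp)$ volume $1$.

Suppose that $\Psi_\vp$ is the pull-back to $\Mat_2(\vo_\vp)$ of a function on $\Mat_2(k)$, where $k=\vo/\vp$ has $p$ elements. By \eqref{Defht}, $\widetilde H_\vp(\omega)=0$ if $\Cond(\omega)>p$. If $\omega$ restricts to a non-trivial character $\eta$ of $k^\times$, then
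\begin{equation}\label{Ram}
\widetilde H_\vp(\omega)=(p-1)^{-4}\sum_{x\in(k^\times)^4}\Psi_\vp(x)\,\eta\Big(\frac{x_1x_4}{x_2x_3}\Big).
\end{equation}
Put $u=p^{-1/2-s}$ and $u'=p^{-1/2+s}$. Put also $b_u(0)=u$, and $b_u(x)=(1-u)/(p-1)$ for $x\in k^\times$. Then
\begin{equation}\label{Unram}
\widetilde H_\vp(|\cdot|^s)=\sum_{x\in k^4}\Psi_\vp(x)\,b_u(x_1)b_{u'}(x_2)b_{u'}(x_3)b_u(x_4).
\end{equation}

\section{Local Analysis at Archimedean Places}

Suppose first that $v$ is real and that the spectral parameter of $\chi_{0,v}$ has absolute value $T$, large in terms of $B$ and $\epsilon$. Let $\Delta=T^\epsilon$. The test function of \cite[\S3.3.2]{BFW} has non-negative weight, which is $\gg\Delta^{-1}$ at $\pi(\mathrm{sgn}^a|\cdot|^{i\tau})$ for $a=0,1$ and $\big||\tau|-T\big|\leq\Delta$. We multiply this test function by $\Delta$, which gives (A1). Then (A2) is \cite[Theorem 1.6 (1)]{BFW}, and (A3) is \cite[Corollary 5.3]{BFW}, as applied in Lemma 5.4 there.

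In all remaining cases $X_v$ lies in a fixed compact set $X$. For $\phi\in C_c^\infty(\GL_2(\F_v))$ put $\phi^*(g)=\overline{\phi(g^{-1})}$, and define $\Psi_v$ by $\Psi_v|\det|=\phi*\phi^*$. Then \eqref{Defh} becomes
$$h_v(\pi)=\sum_\varphi|Z(\pi(\phi)\varphi)|^2\geq0.$$
Given $\mu_0\in X$, choose a smooth vector of $\pi(\mu_0)$ on which $Z$ does not vanish, and take $\phi$ close to the Dirac mass. Along a flat section the Whittaker function and its zeta integral vary continuously. Hence $h_v(\pi(\mu))\gg1$ for $\mu$ near $\mu_0$. By compactness, a finite sum of such functions satisfies (A1) on $X$.

This sum is a fixed Schwartz function. Its Tate integral \eqref{Defht} is meromorphic and decays rapidly in $\Cond(\omega)$, which gives (A2) and (A3).

\section{Local Analysis at non-Archimedean Places}

\subsection{Choice of Test Function}\label{Choice}

At $\vp\mid\vD$ with $\vp\nmid\vN$, the function $\id_{\Mat_2(\vo_\vp)}$ is adapted. At $\vp\mid\vr$ we take $\Nr(\vp)^4$ times the test function of \cite[\S4.1]{BFW} attached to $\chi_{0,\vp}$. The three properties are then \cite[Lemma 4.1]{BFW}, \cite[Corollary 4.7]{BFW} and \cite[(5.1)]{BFW}.

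Let $\vp\mid\vq$, and write $\rho$ for $\rho_\vp$. The principal series $\sigma$ of $\PGL_2(k)$ induced from $\rho$ acts on the functions on $k^2-\{0\}$ with $f(cz)=\rho^2(c)f(z)$, by $\sigma(g)f(z)=\bar\rho(\det g)f(zg)$. Since $\rho\neq1$, the vectors fixed by the diagonal torus form a line, spanned by $f_0(z_1,z_2)=\rho(z_1z_2)$. So $f_0$ lies in an irreducible constituent $\sigma'$, which has dimension $p$ or $p+1$. We take $\Psi_\vp$ supported on $\GL_2(\vo_\vp)$ and given there by
$$\Psi_\vp(x)=\langle\sigma(x)f_0,f_0\rangle=\bar\rho(\det x)\sum_{y\in k^\times}\rho\Big(\frac{(x_1y+x_3)(x_2y+x_4)}y\Big).$$
According to which entries vanish in $k$, its values are
\begin{equation}\label{Values}
\begin{array}{c|ccccc}
\text{zero entries}&\text{none}&x_2\text{ or }x_3&x_1\text{ or }x_4&x_2\text{ and }x_3&x_1\text{ and }x_4\\ \hline
\Psi_\vp(x)&Q_\rho(x_1x_4/x_2x_3)&-1&-\rho(-1)&p-1&\rho(-1)(p-1).
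\end{array}
\end{equation}
It follows that $\Psi_\vp(x)=\Psi_\vp(x^{-1})$. Therefore $\Psi_\vp$ and $Q_\rho$ are real.

By Schur orthogonality, $\pi(\Psi_\vp)$ is $(p-1)/\dim\sigma'$ times the orthogonal projection onto the images of $f_0$ under the $\GL_2(\vo_\vp)$-maps $\sigma'\to\pi$. Thus $h_\vp\geq0$. Unramified principal series do not contain $\sigma'$, so
\begin{equation}\label{Vanish}
H_\vp(\pi(|\cdot|^s))=0\quad\text{for all }s.
\end{equation}

For $\mu\in X_\vp$, the vectors of $\pi(\mu)$ fixed by the principal congruence subgroup form a copy of $\sigma$. The image of $f_0$ is fixed by the matrices that are diagonal modulo $\vp$. This group is a diagonal conjugate of $\mathbf K_0[\vp^2]$, and $\pi(\mu)$ has conductor $\vp^2$ and trivial $L$-factor. Hence the image is a diagonal translate of the new vector, and its Kirillov function is proportional to the indicator of one coset of $\vo_\vp^\times$. So $H_\vp(\pi(\mu))\asymp1$, and (A1) holds.

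\subsection{Dual Weight Estimation}

For $\eta\neq1$, \eqref{Ram} and \eqref{Values} give $\widetilde H_\vp(\omega)=\frac p{p-1}G(\rho,\eta)$. Summing over $t$ first in \eqref{DefG}, we find
$$\sum_{t\neq0,1}Q_\rho(t)=-\sum_{y\neq0,-1}\rho\Big(\frac{y+1}y\Big)\big(\rho(-y)+1\big)=1+\rho(-1).$$
By \eqref{Unram} and \eqref{Values}, $\widetilde H_\vp(|\cdot|^s)$ therefore depends on $\rho$ only through $\rho(-1)$. When $u,u'\ll1$ it is $O(1+p|u|^2+p|u'|^2)$. This is $O(1)$ on $\Re s=0$, and $O(p)$ on the discs $|s\mp1/2|\leq1/\log p$. Cauchy's estimates give (A3). Together with the bound $|G|\leq2$ proved below, this establishes Theorem \ref{Local} (1) and (2).

We also need a test function for the amplifier. Let $\lambda_\pi(\vl)$ be the normalized Hecke eigenvalue at a prime $\vl\nmid\vD$ of norm $p$.

\begin{lemma}\label{Hecke}
Replace $\id_{\Mat_2(\vo_\vl)}$ by
$$\Psi_\vl=p^{-1/2}\id_{\Mat_2(\vo_\vl)}+p^{1/2}\id_{\Mat_2(\vo_\vl)-\GL_2(\vo_\vl)}.$$
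Then $h_\vl(\pi)$, which vanishes for ramified $\pi$, is multiplied by $\lambda_\pi(\vl)$. The dual weight $\widetilde H_\vl(\omega)$ vanishes for $\Cond(\omega)>p$. It is $O(p^{-1/2})$ for unitary $\omega$, and also for $\omega=|\cdot|^s$ with $|s\mp1/2|\leq1/\log p$.
\end{lemma}
\begin{proof}
The unramified Godement--Jacquet integral gives
$$\pi(\id_{\Mat_2(\vo_\vl)}|\det|)=L(\tfrac12,\pi)\,\pi(\id_{\GL_2(\vo_\vl)}).$$
The first claim follows from $\lambda_\pi(\vl)=p^{-1/2}+p^{1/2}(1-L(\frac12,\pi)^{-1})$. Formula \eqref{Ram} gives $p^{1/2}/(p-1)$. Since $uu'=1/p$, formula \eqref{Unram} gives
$$p^{-1/2}\Big(1+(2-u)(2-u')+\frac p{p-1}(1-u)^2(1-u')^2\Big).$$
Both have the stated size.
\end{proof}

\subsection{Auxiliary Bounds of Exponential Sums}

We prove Theorem \ref{Local} (3), using the following facts from \cite{Ka12}. The perverse sheaves on $\mathbb G_m/k$ with no Kummer subobject or quotient form a Tannakian category under middle convolution $*$. The unit is $\delta_1$, the dimension is the Euler characteristic, and $*$ preserves purity of weight $0$. The Mellin transform of $N$ at $\eta$ is the sum of its trace function against $\eta$.
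\begin{itemize}
\item[(K1)] If $N$ is pure of weight $0$, its Mellin transform is bounded by $\dim N$. If the $N_i$ have unipotent monodromy at $0$ and $\infty$, then at every $\eta\neq1$ the transform of $N_1*\dots*N_m$ is the product of their transforms (Chapters 2--4).
\item[(K2)] A geometrically irreducible object that is not isomorphic to a non-trivial multiplicative translate of itself is irreducible under the identity component of its geometric Tannakian group. An object whose geometric group is finite is punctual (Chapter 8).
\item[(K3)] Generic ranks satisfy $\rk(N*N')\leq\dim N\cdot\rk N'+\dim N'\cdot\rk N$ (Chapter 28).
\end{itemize}

Put $z=1/(1-t)$. The substitution $y\mapsto-1+(1-t)y$ gives
$$Q_\rho(t)=\sum_{y\in k^\times}\rho(1-y)\,\bar\rho(1-z/y).$$
In the variable $z$ this is a convolution of two hypergeometric sums of type $(1,1)$. Its sheaf is geometrically the hypergeometric sheaf with characters $(1,1;\rho,\bar\rho)$. By \cite[Theorem 8.4.2]{Ka90}, $-Q_\rho$ is therefore the trace function of a geometrically irreducible tame sheaf $\mathcal Q_\rho$ of rank $2$ and weight $1$, lisse outside $t=0,1,\infty$. Its monodromy is unipotent at $t=0$ and $t=\infty$, and has the characters $\rho,\bar\rho$ at $t=1$.

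The middle extension vanishes at $t=1$. So $N_\rho=\mathcal Q_\rho(1)[1]$ is pure of weight $0$, has dimension $2$, and has Mellin transform $G(\rho,\eta)$ at $\eta\neq1$. By (K1), $|G|\leq2$.

The substitution $y\mapsto1/y$ in \eqref{DefG} shows that $Q_\rho(1/t)=\rho(-1)Q_\rho(t)$. As $Q_\rho$ is real, we get $\overline{G(\rho,\eta)}=\rho(-1)G(\rho,\eta)$ for $\eta\neq1$. The same relations hold over all finite extensions of $k$, so $N_\rho$ is geometrically self-dual.

Let $\mathbf G$ be the geometric group of $\bigoplus_iN_{\rho_i}$, which is reductive, and let $V_i$ be the representation corresponding to $N_{\rho_i}$. The only singularity of $N_{\rho_i}$ on $\mathbb G_m$ is $t=1$. By (K2), $V_i$ is irreducible under $\mathbf G^0$. Hence exactly one simple ideal $\mathfrak g_i$ of the Lie algebra of $\mathbf G$ acts non-trivially on $V_i$. This ideal is $\mathbf G$-stable and isomorphic to $\mathfrak{sl}(V_i)$.

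Suppose that $\mathfrak g_i=\mathfrak g_j$. Then $V_j\simeq V_i\otimes D$, where $D=\mathrm{Hom}_{\mathfrak g_i}(V_i,V_j)$ has dimension $1$. By self-duality $\det V_i$ and $\det V_j$ have order at most $2$, so $D$ has finite order. By (K2) it is punctual, and $N_{\rho_j}$ is a translate of $N_{\rho_i}$. The translation fixes the singularity, hence is trivial. Comparing monodromy at $t=1$ gives $\rho_j=\rho_i^{\pm1}$.

Under our hypothesis, some $\mathfrak g_i$ thus acts trivially on every $V_j$ with $j\neq i$. Consequently $\bigotimes_jV_j$ has no invariants, and $N=N_{\rho_1}*\dots*N_{\rho_{2n}}$ has no constituent $\delta_1$. Its trace function satisfies $|t_N(1)|\leq p^{-1/2}\rk N\ll_np^{-1/2}$, by (K3). Finally (K1) and orthogonality give
$$\sum_{\eta\neq1}\prod_{i=1}^{2n}G(\rho_i,\eta)=(p-1)t_N(1)+O_n(1)\ll_np^{1/2}.$$
The complex conjugations only change the sign of this sum, and $\eta=1$ contributes $1$. \qed

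\section{Degenerate Terms}

Let $\Psi_\rho$ be the product of the adapted test functions at $v\mid\vN\vD\infty$ and of $\id_{\Mat_2(\vo_\vp)}$ elsewhere. Let $2\leq P\leq C$, and let $\cP$ be the set of primes $\vl\nmid\vN\vD$ with $P<\Nr(\vl)\leq2P$. For distinct $\vl,\vl'\in\cP$, define $\Psi_{\rho,\vl,\vl'}$ by making the replacement of Lemma \ref{Hecke} at $\vl$ and $\vl'$.

\begin{lemma}\label{Degenerate}
If $\vq\neq\vo$, then $DS$ vanishes on all these test functions. Moreover
$$DG(\Psi_\rho)\lle C,\qquad DG(\Psi_{\rho,\vl,\vl'})\lle C/P.$$
\end{lemma}
\begin{proof}
The first claim follows from \eqref{Vanish}. The poles defining $DG$ have order $O_\F(1)$, so only boundedly many Laurent coefficients of each local factor enter the residues. We multiply the bounds for them given by (A3), and by Lemma \ref{Hecke} with Cauchy's estimates.
\end{proof}

\section{Uniform Bound of Bilinear Forms in Gauss Sums}\label{Bilinear}

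\subsection{Easy Cases}

In this section $\vq$ is any square-free ideal and $q$ is its norm. The letter $\vd$ denotes a divisor of $\vq$, and $d$ its norm. Put $U_\vd=(\vo/\vd)^\times$ and $U=U_\vq$, and let $\pr_\vd:\widehat U\to\widehat U_\vd$ be the projection. Norms, inner products and averages $\E$ on $U$ refer to the probability measure.

For $f=\sum_\alpha\hat f(\alpha)\alpha$, let $\spec f$ be the support of $\hat f$. For a function $m$ on $\widehat U$, put $T_mf=\sum_\alpha m(\alpha)\hat f(\alpha)\alpha$. Let $\mathcal T$ be the set of products $e\beta$, where $e$ is a primitive additive character of $\vo/\vq$ and $\beta\in\widehat U$.

\begin{proposition}\label{Decor}
For every integer $j\geq1$ there is $c_0(j)>0$ with the following property. Let $2\leq\nu\leq q^{c_0(j)}$ and $K=\nu^j$, and let $\cW\subset\widehat U$ satisfy $|\cW|\leq Kq^{1/2}$. Then $\id_\cW$ is majorized by a sum of $\lle1$ functions $m:\widehat U\to[0,\nu]$, each of which satisfies
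\begin{equation}\label{Good}
\langle\psi\,T_ma,T_ma'\rangle\lle K^{-1}\|a\|_\infty\|a'\|_\infty\qquad\text{for all }\psi\in\mathcal T\text{ and all }a,a':U\to\mathbb C.
\end{equation}
\end{proposition}

Fix $\psi=e\beta$. The Gauss sums $g(\alpha)=\sum_{x\in U}\alpha(x)e(x)$ satisfy $|g(\alpha)|\leq q^{1/2}$. Apply this bound modulo $\vd$, with the variable modulo $\vq/\vd$ fixed, and use Cauchy--Schwarz. This gives, for every $\vd$,
\begin{equation}\label{HS}
\langle\psi f,f'\rangle\lle\Big(\frac{|\pr_\vd\spec f|\cdot|\pr_\vd\spec f'|}d\Big)^{1/2}\|f\|_2\|f'\|_2.
\end{equation}
To go further we introduce
$$\cN(f)=\sum_\eta|\widehat{ef}(\eta)|^4=\E_{t\in U}\Big|\E_{x\in U}f(tx)\overline{f(x)}e((t-1)x)\Big|^2.$$
By H\"older's inequality,
\begin{equation}\label{Holder}
|\langle\psi f,f'\rangle|\leq\big(|\spec f'|\cdot\cN(f)\big)^{1/4}\|f'\|_2.
\end{equation}

A set $\cV\subset\widehat U$ is \emph{$K$-regular} if, for every $\vd$, each fibre of $\pr_\vd$ contains at most $K(q/d)^{1/2}$ of its elements. In particular $|\cV|\leq Kq^{1/2}$. Its \emph{energy} $E(\cV)$ is the number of solutions of $\alpha_1\alpha_2=\alpha_3\alpha_4$ in $\cV$.

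\subsection{Sets of Small Energy}

Define
$$\cB(\alpha_1,\alpha_2,\alpha_3,\alpha_4)=\frac1{|U|}\sum_\eta g(\alpha_1\bar\eta)g(\alpha_2\bar\eta)\overline{g(\alpha_3\bar\eta)g(\alpha_4\bar\eta)}.$$
This is the product of the same expressions modulo the primes dividing $\vq$. The next lemma is a form of the identity in \cite{HP}.

\begin{lemma}\label{Barnes}
Let the modulus be a prime of norm $p$. Put $\gamma=\alpha_1\alpha_2\bar\alpha_3\bar\alpha_4$, and let $\delta_{ij}$ be the indicator of $\alpha_i=\alpha_j$. Then
$$\cB=\frac{\alpha_3\alpha_4(-1)}p\,\overline{g(\gamma)}\prod_{i=1,2}\prod_{j=3,4}g(\alpha_i\bar\alpha_j)
+(p-1)^2\Big(\delta_{14}\delta_{23}+\delta_{13}\delta_{24}-\frac{p-1}p\,\delta_{13}\delta_{14}\delta_{23}\delta_{24}\Big).$$
If $\gamma=1$ and $\delta_{23}=\delta_{24}=0$, then $\cB=-p$.
\end{lemma}
\begin{proof}
Open the Gauss sums, and parametrize $x_1x_2=x_3x_4$ by $(z,zuv,zu,zv)$. This gives
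$$\cB=\sum_{u,v,z\in k^\times}\alpha_2\bar\alpha_3(u)\,\alpha_2\bar\alpha_4(v)\,\gamma(z)\,e\big(z(1-u)(1-v)\big).$$
If $\gamma\neq1$, the sum over $z$ is $g(\gamma)\bar\gamma(1-u)\bar\gamma(1-v)$. We then apply twice the Jacobi sum evaluation
$$\sum_u\alpha(u)\bar\gamma(1-u)=\alpha(-1)\,g(\alpha)g(\bar\alpha\gamma)/g(\gamma),$$
which is valid for every $\alpha$. This gives the first term of the formula, and the second term is zero.

If $\gamma=1$, the sum over $z$ is $p-1$ when $u=1$ or $v=1$, and is $-1$ otherwise. So
$$\cB=p(p-1)(\delta_{23}+\delta_{24})-p-(p-1)^2\delta_{23}\delta_{24}.$$
In this case $\delta_{14}=\delta_{23}$ and $\delta_{13}=\delta_{24}$, and the first term of the formula equals
$$-p^{-1}\big(p-(p-1)\delta_{23}\big)\big(p-(p-1)\delta_{24}\big).$$
The difference between the last two expressions is the second term.
\end{proof}

\begin{lemma}\label{Small}
Let $\cV$ be $K$-regular with $E(\cV)\leq q^{3/2}Z^{-12}$, where $K,Z\geq1$. If $|\hat f|\leq q^{-1/4}\id_\cV$, then
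$$\cN(f)\lle K^4Z^{-1}q^{-1/2}.$$
\end{lemma}
\begin{proof}
We have
$$\cN(f)=|U|^{-3}\sum_{\alpha_1,\dots,\alpha_4\in\cV}\hat f(\alpha_1)\hat f(\alpha_2)\overline{\hat f(\alpha_3)\hat f(\alpha_4)}\,\cB(\alpha_1,\dots,\alpha_4).$$
Expand $\cB$ by choosing one of the four summands of Lemma \ref{Barnes} at each prime. There are $\lle1$ choices. Fix one, let $\vd$ be the product of the primes where a product of $\delta$'s was chosen, and let $\cN_\vd$ be its contribution to $\cN(f)$. We bound $\cN_\vd$ in two ways.

First, the chosen term has size at most $q^{3/2}d^{1/2}$. On its support, $\alpha_1$ and $\alpha_2$ determine $\pr_\vd\alpha_3$ and $\pr_\vd\alpha_4$. By regularity the support has at most $K^4q^2/d$ points. Hence
\begin{equation}\label{First}
\cN_\vd\lle K^4q^{-1/2}d^{-1/2}.
\end{equation}

Second, on the support $\gamma$ is trivial at $\vd$, so its local Gauss sums there equal $-1$. The chosen term can therefore be written as
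$$qd\cdot\overline{g(\gamma)}\prod_{i=1,2}\prod_{j=3,4}c_{ij}(\alpha_i,\alpha_j),\qquad|c_{ij}|\leq1.$$
No factor $c_{ij}$ involves both $\alpha_1$ and $\alpha_2$. Let $D_\eta$ be the matrix $(g(\alpha_1\alpha_2\bar\eta))_{\alpha_1,\alpha_2\in\cV}$, and let $r(\eta)$ count the representations $\eta=\alpha_3\alpha_4$ with $\alpha_3,\alpha_4\in\cV$. Fixing $\alpha_3$ and $\alpha_4$, we get
\begin{equation}\label{OpNorm}
\cN_\vd\lle q^{-3}d\,|\cV|\sum_\eta r(\eta)\|D_\eta\|_{\mathrm{op}}.
\end{equation}

Now
$$\sum_\eta\|D_\eta\|_{\mathrm{op}}^4\leq\sum_\eta\mathrm{Tr}\,(D_\eta D_\eta^*)^2
=|U|\sum_{\alpha_1,\alpha_1',\alpha_2,\alpha_2'\in\cV}\cB(\alpha_1\alpha_2,\alpha_1'\alpha_2',\alpha_1'\alpha_2,\alpha_1\alpha_2').$$
By Lemma \ref{Barnes}, the local factor at $\vp$ is $-p$ unless $\alpha_1=\alpha_1'$ or $\alpha_2=\alpha_2'$ at $\vp$, in which case it is $O(p^2)$. Summing over coprime divisors $\vd_1,\vd_2$ at which these coincidences occur, and using regularity, we find
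$$\sum_\eta\|D_\eta\|_{\mathrm{op}}^4\lle q^2\sum_{\vd_1,\vd_2}d_1d_2\cdot\frac{K^4q^2}{(d_1d_2)^{1/2}}\lle K^4q^{9/2}.$$
We also have $\|r\|_{\ell^{4/3}}\leq\|r\|_{\ell^1}^{1/2}\|r\|_{\ell^2}^{1/2}=|\cV|\,E(\cV)^{1/4}$. H\"older's inequality in \eqref{OpNorm} now gives
\begin{equation}\label{Second}
\cN_\vd\lle K^3q^{-1/2}dZ^{-3}.
\end{equation}
We use \eqref{First} if $d\geq Z^2$, and \eqref{Second} otherwise.
\end{proof}

\subsection{Bounded Functions with Structured Spectrum}

For $A\subset\widehat U$, let $A^aA^{-b}$ be the set of products of $a$ elements of $A$ and $b$ inverses of elements of $A$.

\begin{lemma}\label{Flat}
Let $\|f\|_\infty\leq1$ and $\spec f\subset A$, where $A'=A^2A^{-2}$ is $K$-regular and $K\geq1$. Then
$$\cN(f)\lle K^{3/2}q^{-2/3}.$$
\end{lemma}
\begin{proof}
In the second formula for $\cN(f)$, consider the $t$ for which $\gcd(t-1,\vq)=\vd$. Put $U'=U_{\vq/\vd}$ and $q'=q/d$, and let $e'$ be the component of $e$ modulo $\vq/\vd$. For $t,x,y\in U'$ define
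$$f_t(x)=\E_{z\in U_\vd}f(z,tx)\overline{f(z,x)},\qquad\phi(t,y)=\E_{x\in U'}f_t(x)e'(yx).$$
The contribution of $\vd$ to $\cN(f)$ is
$$I_\vd=|U_\vd|^{-1}\,\E_{t\in U'}\id_{U'}(t-1)\,|\phi(t,t-1)|^2.$$
We have $|f_t|\leq1$. The spectrum of $f_t$ lies in $AA^{-1}\cap\ker\pr_\vd$, which has at most $Kq'^{1/2}$ elements. Expanding $f_t$ in characters and bounding the Gauss sums gives
$$\|\phi\|_\infty^2\lle Kq'^{-1/2},\qquad\|\phi\|_2^2\lle q'^{-1}.$$
The first bound yields $I_\vd\lle Kq^{-1/2}d^{-1/2}$, which suffices for $d\geq q^{1/3}$.

For smaller $d$, note that the spectrum of $|\phi|^2$ on $U'\times U'$ lies in $A''\times A''$, where $A''=\pr_{\vq/\vd}A'$. Put $J(\alpha,\alpha')=\E_{t\in U'}\alpha(t)\alpha'(t-1)$. By Cauchy--Schwarz and Parseval,
$$I_\vd\lle d^{-1}\|\phi\|_\infty\|\phi\|_2\Big(\sum_{\alpha,\alpha'\in A''}|J(\alpha,\alpha')|^2\Big)^{1/2}.$$
Let $\vd_1$ be the largest divisor of $\vq/\vd$ at which both $\alpha$ and $\alpha'$ are trivial. The bound for Jacobi sums gives $|J|^2\lle d_1/q'$. By regularity, at most $K^2q/d_1$ pairs have a given $\vd_1$. So the last sum is $\lle K^2d$, and $I_\vd\lle K^{3/2}q^{-3/4}d^{1/4}$. This suffices for $d\leq q^{1/3}$.
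\end{proof}

\subsection{Proof of Proposition \ref{Decor}}

We use three standard facts about finite non-empty subsets of an abelian group \cite[Chapters 2 and 6]{TV}.
\begin{itemize}
\item \emph{Balog--Szemer\'edi--Gowers.} If $E(\cV)\geq|\cV|^3/Y$ with $Y\geq2$, then some $A\subset\cV$ has $|A|\geq Y^{-O(1)}|\cV|$ and $|AA^{-1}|\leq Y^{O(1)}|\cV|$.
\item \emph{Pl\"unnecke--Ruzsa.} If $|AA^{-1}|\leq Y|A|$, then $|A^aA^{-b}|\leq Y^{a+b}|A|$.
\item \emph{Triangle inequality.} We have $|X|\cdot|A_1A_2^{-1}|\leq|A_1X^{-1}|\cdot|XA_2^{-1}|$.
\end{itemize}
Put $n=q^{1/2}$, and normalize $\|a\|_\infty,\|a'\|_\infty\leq1$. None of the functions $m$ constructed below depends on $\psi$, $a$ or $a'$.

\smallskip
\emph{Step 1: popular fibres.} Let $\cW_\vd$ be the part of $\cW$ lying in those fibres of $\pr_\vd$ that contain more than $K^2(q/d)^{1/2}$ elements of $\cW$. Then $|\pr_\vd\cW_\vd|\leq d^{1/2}/K$, so $m=\id_{\cW_\vd}$ satisfies \eqref{Good} by \eqref{HS}. The remaining set $\cV=\cW-\bigcup_\vd\cW_\vd$ is $K^2$-regular.

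\smallskip
\emph{Step 2: small energy.} Call $A\subset\cV$ a \emph{$Y$-piece} if $|A|\geq n/Y$ and $|AA^{-1}|\leq Yn$. Apply Balog--Szemer\'edi--Gowers repeatedly. This partitions $\cV$ into a set $\cV_0$ with $E(\cV_0)\leq n^3K^{-252}$ and at most $Y_0$ sets that are $Y_0$-pieces, where $K^2\leq Y_0\leq K^{O(1)}$.

We check \eqref{Good} for $m=\id_{\cV_0}$. At most $n/K^4$ coefficients of $T_ma$ exceed $K^2q^{-1/4}$. By \eqref{HS} with $\vd=\vq$, they contribute $\lle K^{-3/2}$. For the remaining part $f$, Lemma \ref{Small} with $Z=K^{21}$ gives $\cN(f)\lle K^{8+8-21}n^{-1}$. By \eqref{Holder} it contributes $\lle K^{-1}$.

\smallskip
\emph{Step 3: a multiplier for one piece.} Let $A$ be a $Y$-piece with $Y\geq K^2$. We claim that $A^aA^{-b}$ is $Y^{O_{a,b}(1)}$-regular. Let $X$ be its intersection with a fibre of $\pr_\vd$. Translates of $X$ by elements of $A$ from different fibres are disjoint. Hence
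$$|X|\cdot|\pr_\vd A|\leq|A^{a+1}A^{-b}|\leq Y^{2(a+b+1)}|A|.$$
The claim follows, because $|A|\leq|\pr_\vd A|\cdot K^2(q/d)^{1/2}$.

Put $A^+=A^2A^{-1}$ and $m_A=|A|^{-1}\id_{A^2}*\id_{A^{-1}}$. Then $\id_A\leq m_A\leq\id_{A^+}$. By Cauchy--Schwarz, the convolution kernel of $T_{m_A}$ has $L^1$-norm at most $(|A^2|/|A|)^{1/2}$. So $\|T_{m_A}a\|_\infty\leq Y^{O(1)}$. Lemma \ref{Flat}, applied with the spectrum $A^+$, gives
\begin{equation}\label{Piece}
\cN(T_{m_A}a)\lle Y^{O(1)}q^{-2/3}.
\end{equation}

\smallskip
\emph{Step 4: overlaps.} The sum of the $m_A$ may exceed $\nu$, so we merge pieces that overlap too much. Suppose we have $s\leq Y$ sets that are $Y$-pieces, with $Y\geq K^2$. Call $A_1$ and $A_2$ \emph{adjacent} if $|A_1^+\cap A_2^+|\geq nY^{-b}$, where $b$ is a large absolute constant. Each piece is adjacent to itself.

For adjacent pieces, the triangle inequality with $X=A_1^+\cap A_2^+$ gives $|A_1A_2^{-1}|\leq Y^{O(b)}n$. A second application gives a bound of the same form for two pieces adjacent to a common third. So any union of pieces adjacent to a given one is a $Y^{O(b)}$-piece.

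As long as some remaining piece is adjacent to at least $\nu$ remaining pieces, we remove those pieces and set their union aside. This produces at most $s/\nu$ unions. Each surviving piece is adjacent to fewer than $\nu$ survivors.

Let $m_0$ be the sum of the $m_A$ over the survivors. Let $X_0$ be the union of the sets $A_1^+\cap A_2^+$ over non-adjacent survivors. Then $|X_0|\leq nY^{2-b}$ and $m_0\leq Y$. Outside $X_0$ we have $m_0\leq\nu$, because the survivors whose $A^+$ contains a given point outside $X_0$ are pairwise adjacent. The survivors are therefore covered by two functions with values in $[0,\nu]$, namely
$$\id_{X_0}\qquad\text{and}\qquad m=m_0-m_0\id_{X_0}.$$
The first satisfies \eqref{Good} by \eqref{HS}. For the second, $T_ma'$ has $L^2$-norm at most $Y$ and a spectrum of size at most $Y^{O(1)}n$. We apply \eqref{Holder} and \eqref{Piece} to each $T_{m_A}a$, and \eqref{HS} to $T_{m_0\id_{X_0}}a$. This gives
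\begin{equation}\label{Round}
\langle\psi\,T_ma,T_ma'\rangle\lle Y^{O(1)}\big(q^{-1/24}+Y^{-b/2}\big),
\end{equation}
where the exponent $O(1)$ is absolute and independent of $b$. We fix $b$ so large that the second term is at most $1/K$.

Now repeat Step 4 with the unions that were set aside, and with $Y^{O(b)}$ in place of $Y$. We start with at most $Y_0=\nu^{O(j)}$ pieces, and each round divides their number by at least $\nu$. So none is left after $O(j)$ rounds, and $Y\leq\nu^{O_j(1)}$ throughout. If $c_0(j)$ is small enough, the first term of \eqref{Round} is also at most $1/K$ in every round. \qed

\section{Fourth Moment Bound over Thin Sets}

\subsection{Proof of Theorem \ref{Sieve}}\label{SieveProof}

We may conjugate all the characters. For $u\in U$ put
$$a_\xi(u)=\sum_{x\equiv u\ (\vq)}a(x)\bar\xi(x)\ll N/q.$$
It suffices to show that
$$\sum_{\xi\in\Xi}\sum_{\eta\in\cW}|\hat a_\xi(\eta)|^2\lle\nu(N/q)^2,\qquad\nu=\Lambda^{1/M}.$$
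Note that $|\Xi|\ll\Lambda^2$. If $\nu<2$, Parseval's identity is enough. Otherwise we apply Proposition \ref{Decor} with $j=M(M+8)$ and $c(M)=\min(1,c_0(j))$, so that $K=\Lambda^{M+8}$.

Let $m$ be one of the resulting functions. Put $f_\xi=T_ma_\xi$, extended by zero to $\vo/\vq$, and
$$\Sigma=\sum_{\xi,\eta}m(\eta)|\hat a_\xi(\eta)|^2=\frac1{|U|}\sum_xa(x)\,\overline{\sum_\xi\xi(x)f_\xi(x)}.$$
Majorize the box by a translate and dilate $W$ of a fixed non-negative Schwartz function whose Fourier transform has compact support. If $x_0+\vb$ is the given class, Cauchy--Schwarz gives
$$\Sigma^2\lle\frac N{q^2}\sum_{\xi,\xi'}\Big|\sum_{x\in x_0+\vb}W(x)\,\xi\bar\xi'(x)f_\xi(x)\overline{f_{\xi'}(x)}\Big|.$$
Let $\vm,\vm'$ be the moduli of $\xi,\xi'$, and apply Poisson summation modulo $\mathfrak c=\vb\vq\vm\vm'$. The frequencies $\mu\in(\mathfrak c\vD)^{-1}$ lie in a centred box of volume $O(1/(N\Nr(\vb)))$. By the Chinese remainder theorem each contributes $O(N|\langle e_\mu f_\xi,f_{\xi'}\rangle|)$, where $e_\mu$ is the component modulo $\vq$ of $x\mapsto\exp(2\pi i\,\mathrm{Tr}(\mu x))$.

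Since the characters in $\Xi$ are primitive, the term $\mu=0$ vanishes unless $\xi=\xi'$. These terms total
$$\ll N\sum_\xi\|f_\xi\|_2^2\leq N\nu\Sigma.$$

For each pair $\xi,\xi'$ there are $O(q\Lambda^2/N)=O(\Lambda^2)$ non-zero frequencies. Let $\vd$ be the product of the primes at which $e_\mu$ is trivial. Then $\mu\in\vd(\mathfrak c\vD)^{-1}$, which forces $d\ll\Lambda^2$. Write $e_\mu$ as a primitive additive character times an additive character modulo $\vd$, and expand the latter over $\widehat U_\vd$. This expresses $e_\mu$ on $U$ as a combination of $O(\Lambda^2)$ elements of $\mathcal T$, with coefficients of modulus at most $1$. By \eqref{Good}, the non-zero frequencies total
$$\lle N\cdot\Lambda^4\cdot\Lambda^2\cdot\Lambda^2\cdot K^{-1}(N/q)^2\leq N(N/q)^2.$$
Thus $\Sigma^2\lle(N/q)^2\big(\nu\Sigma+(N/q)^2\big)$, and so $\Sigma\lle\nu(N/q)^2$. \qed

\subsection{Passage to $L$-functions}

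We return to $\chi_0$, and assume that $C$ is large. Write $\vN=\vq_1\vq_2$ with $\vq_1\mid\vq$, and let $q_i=\Nr(\vq_i)$. Put $T_v=C^\epsilon C_v$ for $v\mid\infty$. Let $\eta$ be a character modulo $\vq_1$, and let $\xi$ be a primitive character whose modulus $\vm$ is prime to $\vN$. Define
$$\cM(\eta,\xi)=\int|L(\tfrac12,\omega)|^4\,d\omega.$$
The integral is over the $\omega$ of level dividing $\vN\vm$ that restrict to $\eta\xi$ on the units at $\vq_1\vm$ and satisfy $\Cond(\omega_v)\leq T_v$ for all $v\mid\infty$.

Let $\vm_0$ be prime to $\vN$ with $\Nr(\vm_0)\leq C$. The fourth moment bound \cite[Theorem 1.9]{BFW}, which holds over every number field, gives
\begin{equation}\label{Full}
\sum_{\xi:\ \vm\mid\vm_0}\ \sum_\eta\cM(\eta,\xi)\lle C\cdot\Nr(\vm_0).
\end{equation}

\begin{proposition}\label{Thin}
Let $1\leq\Lambda\leq q_1^{c(M)}$, and let $\cW$ be a set of at most $\Lambda^Mq_1^{1/2}$ characters modulo $\vq_1$. Let $\Xi$ be a set of primitive characters whose moduli are prime to $\vN$, have norm at most $\Lambda$, and have no prime factor of norm at most $\log^2C$. Then
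$$\sum_{\xi\in\Xi}\sum_{\eta\in\cW}\cM(\eta,\xi)\lle C\Lambda^{1+1/M}.$$
\end{proposition}
\begin{proof}
Let $U_\infty$ be the box $|x_v-1|\leq c/T_v$. We take the constant $c$ so small that $\Re\,\omega_\infty\geq1/2$ on $U_\infty$ for all the $\omega$ that occur. Let $1/T$ be its volume, and put
$$X=C^{3\epsilon}\,\Nr(\vN)\,T\Lambda\lle C\Lambda.$$
All our characters have $\Cond(\omega)\ll XC^{-3\epsilon}$.

\smallskip
\emph{Step 1: polynomials of a single length.} Apply the approximate functional equation \cite[Theorem 5.3 and Proposition 5.4]{IK} to $L(s,\omega)^2$. Its two sums have equal modulus. If $\omega$ is a power of the norm there is also a polar term, which contributes $\lle1$ in total; we omit it below.

Factor each ideal as $\vn_0\vn$, with $\vn_0\mid(\vN\vm)^\infty$ and $\vn$ prime to $\vN\vm$. The terms with $\Nr(\vn)>XC^{-2\epsilon}$ are negligible. We separate the weight by Mellin inversion on $\Re s=\epsilon$, sum over $\vn_0$ absolutely, and split $\Nr(\vn)$ into dyadic ranges $[X',2X')$. This bounds $|L(\frac12,\omega)|^4$ by an average of squares of Dirichlet polynomials of lengths $X'\leq XC^{-2\epsilon}$.

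Multiply a polynomial of length $X'$ by $\sum_\vp\pm\bar\omega(\vp)$, with independent random signs. Here $\vp\nmid\vN\vm$ and $X/X'<\Nr(\vp)\leq2X/X'$. The mean square of this factor is the number of such primes, which is $\gg X/(X'\log X)$. With the divisor bound we obtain
\begin{equation}\label{AFE}
|L(\tfrac12,\omega)|^4\lle C^{-10}+\frac1X\,\E_b\Big|\sum_{\substack{X<\Nr(\vn)\leq4X\\(\vn,\vN\vm)=1}}b(\vn)\bar\omega(\vn)\Big|^2.
\end{equation}
The average is for a probability measure on sequences with $|b|\leq1$, and this measure is independent of $\omega$ and $\vm$. The term $C^{-10}$ is negligible, and we may fix $b$.

\smallskip
\emph{Step 2: from ideals to integers.} Each ideal class contains a prime $\mathfrak a\nmid\vN$ of norm at most $\log^2C$. By hypothesis it divides no $\vm$. Restrict $\vn$ to the inverse class, and put $X_1=X\cdot\Nr(\mathfrak a)$. Choose a generator $x$ of $\vn\mathfrak a$ in $X_1^{1/[\F:\mathbb Q]}\mathcal K$, where $\mathcal K\subset\F_\infty^\times$ is a fixed compact set.

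If $\lambda$ is the character modulo $\vN\vm$ induced by $\omega$, then $\bar\omega(\vn)=\omega(\mathfrak a)\lambda(x)\omega_\infty(x)$. So we may replace the sum in \eqref{AFE} by
$$D(\omega)=\sum_{x\in\vo}a(x)\lambda(x)\omega_\infty(x).$$
Here $|a|\leq1$, and $a$ is independent of $\omega$ and $\vm$ and is supported in $X_1^{1/[\F:\mathbb Q]}\mathcal K$.

\smallskip
\emph{Step 3: Gallagher's argument.} For $y\in\F_\infty^\times$ put $\Phi_\lambda(y)=\sum_{x\in yU_\infty}a(x)\lambda(x)$. Its integral against $\omega_\infty$ is $D(\omega)\int_{U_\infty}\bar\omega_\infty\,d^\times u$, which has modulus $\gg|D(\omega)|/T$.

For given $\lambda$, the character $\omega_\infty$ ranges over a coset of the dual of $\F_\infty^\times/\vo^\times$, and it determines $\omega$ up to a class group character. The support of $\Phi_\lambda$ maps to this quotient with fibres of bounded size. Plancherel's formula on the quotient gives
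$$\int|D(\omega)|^2\,d\omega\ll T^2\int|\Phi_\lambda(y)|^2\,d^\times y,$$
where the left side is over our $\omega$ with the given $\lambda$. Now sum over the component of $\lambda$ modulo $\vq_2$, by orthogonality. We are left with
$$\frac{q_2T^2}X\int\sum_{x_0\bmod\vq_2}\ \sum_{\xi\in\Xi}\sum_{\eta\in\cW}\Big|\sum_{\substack{x\in yU_\infty\\x\equiv x_0\ (\vq_2)}}a(x)\eta(x)\xi(x)\Big|^2d^\times y.$$
The variable $y$ is confined to a set of bounded measure, and $yU_\infty$ is a box of volume $\asymp X_1/T$. Theorem \ref{Sieve} applies with modulus $\vq_1$, with $\vb=\vq_2$, and with $N\asymp X_1/(q_2T)$, which exceeds $q_1$. The last expression is therefore $\lle\Lambda^{1/M}X\lle C\Lambda^{1+1/M}$.
\end{proof}

\section{Proof of Central Result}

\subsection{A Well-Spread Set of Exceptions}

We may assume that $\kappa\leq1$ and that $C$ is large. Put
$$n=\lceil2/\kappa\rceil,\qquad M=4n+3,\qquad\sigma=\kappa\,c(M)/5,\qquad P=C^\sigma,\qquad\delta=\sigma/13.$$
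We take $\epsilon$ small in terms of $\sigma$ and $\F$. Suppose, for a contradiction, that there are at least $C^\kappa$ exceptional $\rho$. For each of them choose $\chi_\rho\in\mathcal F(\rho)$ with $|L(\frac12,\chi_\rho)|\geq V$, where $V\asymp C^{1/6-\delta}$.

At each $\vp\mid\vq$, divide the characters modulo $\vp$ into four classes, so that each class has constant parity and contains no two distinct characters inverse to each other. By the pigeonhole principle, there is a set $\cR_0$ of $\gg C^{\kappa-\epsilon}$ exceptions whose components at each $\vp$ lie in one class.

Choose a divisor $\vq_0\mid\vq$ and a fibre $\cR\subset\cR_0$ of $\pr_{\vq_0}$ for which $|\cR|\cdot\Nr(\vq_0)^{1/2n}$ is maximal. Put $R=|\cR|$ and $\vq_1=\vq/\vq_0$. Maximality has two consequences:
\begin{itemize}
\item[(1)] $q_1\geq R\geq|\cR_0|\,C^{-1/2n}\geq C^{\kappa/2}$, and hence $4P^2\leq q_1^{c(M)}$;
\item[(2)] for $\vd\mid\vq_1$ of norm $d$, each fibre of $\pr_\vd$ contains at most $Rd^{-1/2n}$ elements of $\cR$.
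\end{itemize}
For $\rho\in\cR$ and $\eta$ modulo $\vq_1$, write $G(\rho,\eta)=\prod_{\vp\mid\vq_1}G(\rho_\vp,\eta_\vp)$. Then $G(\rho,\eta)\lle1$.

\begin{lemma}\label{Moment}
If $|x_\rho|\leq1$, then
$$\sum_\eta\Big|\sum_{\rho\in\cR}x_\rho G(\rho,\eta)\Big|^{2n}\lle R^{2n}q_1^{1/2}.$$
\end{lemma}
\begin{proof}
Expand the power. Given $\rho_1,\dots,\rho_{2n}\in\cR$, let $\vd$ be the product of the $\vp\mid\vq_1$ at which each component $\rho_{i,\vp}$ occurs at least twice. By Theorem \ref{Local} (3), the sum over $\eta$ is $\lle(q_1d)^{1/2}$.

At each $\vp\mid\vd$, at least $n$ components repeat an earlier one. Fix the pattern of these repetitions at all $\vp\mid\vd$; there are $\lle1$ patterns. Then each $\rho_i$ is determined by its predecessors modulo some $\vd_i\mid\vd$, and $\prod_i\Nr(\vd_i)\geq d^n$. By (2), there are at most $R^{2n}d^{-1/2}$ tuples with this pattern. The lemma follows.
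\end{proof}

\subsection{Amplification}

By (A1) and the inequality $L(\frac12,\pi)\geq0$ of \cite{Guo}, the terms of $h(\Psi_\rho)$ define a positive measure $\mu_\rho$ on automorphic representations. These representations are unramified at the primes of $\cP$. Their eigenvalues $\lambda_\pi(\vl)$ are real, and are $O(P^{1/4})$ by \cite{GJ}.

\begin{lemma}\label{Lower}
For each $\rho\in\cR$ there are signs $x_{\rho,\vl}=\pm1$ such that
$$V^6P^2\lle\int\Big(\sum_{\vl\in\cP}x_{\rho,\vl}\lambda_\pi(\vl)\Big)^2d\mu_\rho(\pi).$$
\end{lemma}
\begin{proof}
We keep only the representations $\pi(\chi_\rho|\cdot|^{i\tau})$ with $|\tau|\leq C^{-\epsilon}$. On them the amplifier is
$$A(\tau)=2\sum_{\vl\in\cP}x_{\rho,\vl}\cos(\theta_\vl-\tau\log\Nr(\vl)),\qquad\chi_\rho(\vl)=e^{i\theta_\vl}.$$
Since $|\cos\theta|+|\sin\theta|\geq1$, we can choose the signs so that $|A(0)|+|A'(0)|\geq|\cP|$. Note that $|\cP|\gg P/\log P$.

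By the standard upper bound on the line $\Re s=1$, there is $\tau_0\in[-1,1]$ such that
$$L(1+2i\tau,\chi_\rho^2)\lle|\tau-\tau_0|^{-1}\qquad(-\tfrac12\leq\tau\leq\tfrac12).$$
Here $\tau_0$ is the pole if there is one in $[-1,1]$, and $\tau_0=1$ otherwise. By (A1), it is enough to bound from below
$$I=\int_{|\tau|\leq C^{-\epsilon}}\big|L(\tfrac12+i\tau,\chi_\rho)^3\cdot A(\tau)\cdot(\tau-\tau_0)\big|^2\,d\tau.$$

The three factors are holomorphic and $O(C^3)$ on the disc $|\tau|\leq1/2$. Put $\tau=C^{-\epsilon}z$. For $z\in[-1,1]$, each factor agrees up to $O(C^{-10})$ with its Taylor polynomial in $z$ of degree $\lceil20/\epsilon\rceil$. The coefficient norms of these polynomials are at least $V^3$, $C^{-\epsilon}|\cP|$ and $C^{-\epsilon}$ respectively. In bounded degree all norms are equivalent, and by compactness the norm of a product is comparable to the product of the norms. Hence $I\gg C^{-5\epsilon}V^6|\cP|^2$.
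\end{proof}

Expand the square in Lemma \ref{Lower}. The diagonal contributes $O(P^{3/2}h(\Psi_\rho))$. By Lemma \ref{Hecke}, a pair $\vl\neq\vl'$ contributes $x_{\rho,\vl}x_{\rho,\vl'}h(\Psi_{\rho,\vl,\vl'})$.

We apply Theorem \ref{Moto} and Lemma \ref{Degenerate} to each of these terms. On the fourth moment side, the $\omega$ with $\Cond(\omega_v)>T_v$ for some $v\mid\infty$ contribute $O(C^{-10})$, by (A2) and the convexity bound. In particular \eqref{Full} gives $h(\Psi_\rho)\lle C$.

Now sum over $\rho\in\cR$. Outside $\vq_1$ the test functions do not depend on $\rho\in\cR$. The parities are constant on $\cR$, so the factors $c$ in Theorem \ref{Local} (2) do not depend on $\rho$ either. Writing
$$F_{\vl,\vl'}(\eta)=\sum_{\rho\in\cR}x_{\rho,\vl}\,x_{\rho,\vl'}\,G(\rho,\eta),$$
we obtain from (A2) and Lemma \ref{Hecke}
\begin{equation}\label{Amplified}
RV^6P^2\lle RCP^{3/2}+\frac1P\sum_{\vl\neq\vl'}\ \sum_{\xi:\ \vm\mid\vl\vl'}\ \sum_\eta|F_{\vl,\vl'}(\eta)|\,\cM(\eta,\xi).
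\end{equation}

\subsection{Bound of the Dual Side}

Let $\cW$ be the set of $\eta$ such that $|F_{\vl,\vl'}(\eta)|>RP^{-2}$ for some pair $\vl\neq\vl'$. By Lemma \ref{Moment}, $|\cW|\lle P^{4n+2}q_1^{1/2}$. Hence $|\cW|\leq P^Mq_1^{1/2}$.

By \eqref{Full}, the $\eta\notin\cW$ contribute to \eqref{Amplified}
$$\lle P^{-1}\cdot P^2\cdot RP^{-2}\cdot CP^2=RCP.$$

For $\eta\in\cW$ we use the trivial bound $F_{\vl,\vl'}(\eta)\lle R$. For $i=0,1,2$, let $\Xi_i$ be the set of primitive $\xi$ whose modulus is a product of $i$ distinct primes of $\cP$. Each $\xi\in\Xi_i$ occurs for $O(P^{2-i})$ pairs $\vl,\vl'$. Moreover
$$\sum_{\xi\in\Xi_i}\sum_{\eta\in\cW}\cM(\eta,\xi)\lle CP^{i+2/M}.$$
For $i=0$ this is \eqref{Full}, and for $i=1,2$ it is Proposition \ref{Thin} with $\Lambda=(2P)^i$. So the $\eta\in\cW$ contribute $\lle RCP^{1+2/M}\leq RCP^{3/2}$.

Dividing \eqref{Amplified} by $RP^2$, we conclude that
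$$V^6\lle CP^{-1/2}=C^{1-\sigma/2}.$$
On the other hand $V^6\gg C^{1-6\sigma/13}$. For small $\epsilon$ and large $C$ this is a contradiction, and Theorem \ref{Main} is proved. \qed

\end{document}
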